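\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem*{problem}{Problem}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vep}{\varepsilon}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\thk}{\operatorname{th}}

\title{On mild mixing and joinings of von Neumann flows\\ without Diophantine conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be any ergodic interval exchange transformation, for instance any
irrational rotation, and let $f$ be a piecewise absolutely continuous roof
function with $\int f'\neq0$. We show that the special flow $T^f$ is mildly
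mixing, that it has the finite extension property for joinings, and that it is a
finite extension of a flow with minimal self-joinings. Mild mixing persists for
roofs of bounded variation whose continuous singular part has variation less
than $|\int f'|$, and this bound is sharp. The flow itself has minimal
self-joinings in two cases: over almost every interval exchange, if $f$ is
continuous on the exchanged intervals, and over every irrational rotation, if the
jumps of $f$ cannot be divided into several groups with equal sums.
\end{abstract}

\section{Introduction}
A probability-preserving flow is mildly mixing if it has no non-trivial rigid
factor. This notion, due to Furstenberg and Weiss \cite{FW}, lies strictly between
weak mixing and mixing. A natural class in which to test it is that of \emph{von
Neumann flows}, by which we mean special flows over ergodic interval exchange
transformations under piecewise absolutely continuous functions whose jumps have
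a non-zero sum. Their weak mixing goes back to von Neumann \cite{vN}, with
extensions in \cite{ILM,Ka01}. None of them is mixing \cite{Ko72,Ka80}.

Fr\k{a}czek and Lema\'nczyk \cite{FL06} proved that a von Neumann flow over a
rotation with \emph{bounded partial quotients} is mildly mixing. They established
a version of Ratner's property \cite{Rat} and deduced the \emph{finite extension
property}: an ergodic joining with another flow is either the product measure or a
finite extension of that flow. They also asked whether such flows can have minimal
self-joinings (MSJ), and later found examples, again with bounded partial quotients
\cite{FL09}. Under the same arithmetic assumption Kanigowski \cite{Kan} obtained
mild mixing for certain roofs with infinitely many jumps. Kanigowski and
Ku\l aga-Przymus \cite{KK} obtained it for roofs with symmetric logarithmic
singularities over interval exchanges of bounded type. The results known to us for
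arbitrary rotations concern other questions, such as rank \cite{KS} and disjointness
\cite{DK} for roofs with one jump. Zhai \cite{Zh}, who proved MSJ for typical
Arnol'd flows, records that it is unclear whether typical von Neumann flows are
even $2$-simple.

In this paper the arithmetic assumption is removed altogether. We prove that
\emph{every von Neumann flow, over every ergodic interval exchange, is mildly
mixing}. It is in fact enough that the roof $f$ has bounded variation and that its
continuous singular part $f_s$ satisfies $\var f_s<|\int f'|$
(Theorem~\ref{th:mm}). For each irrational rotation the conclusion can fail when
equality holds (Proposition~\ref{pr:sharp}). We then show that \emph{every von
Neumann flow has the finite extension property} (Theorem~\ref{th:fej}) and
\emph{is a finite extension of a flow with MSJ} (Theorem~\ref{th:factor}).

This last extension is usually trivial. Over almost every interval exchange, all von
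Neumann flows whose roof is continuous on the exchanged intervals have MSJ
(Theorem~\ref{th:typ}). Over an arbitrary irrational rotation we determine exactly
which collections of jumps force MSJ: those that cannot be divided into two or more
groups with equal sums (Theorem~\ref{th:rot}). This covers all roofs with one jump,
and almost every collection of jumps, so the typical cases in Zhai's question are
settled. As a consequence, the singular toral flows constructed in \cite{FL06} have
MSJ on their non-trivial ergodic component, whatever the irrational rotation number
(Corollary~\ref{cor:smooth}).

We do not use Ratner's property. The starting point is the stretching of horizontal
intervals, familiar from Kochergin's proof of mixing \cite{Ko75}. Here the stretch
is bounded, but it still prevents the graph of $T^f_t$, for large $t$, from
concentrating near a set which is thin in the flow direction
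(Proposition~\ref{pr:main}). Mild mixing follows directly. The same estimate shows
that two points on different orbits, coupled by a non-product joining, keep a
definite relative distance inside Rokhlin towers (Lemma~\ref{lm:gap}). The passage
from towers to joinings follows the pigeonhole idea behind the joining rank of King
\cite{Ki}, and Theorem~\ref{th:factor} is in the spirit of the structure theorem of
King and Thouvenot \cite{KT}.

\section{Basic definitions and notation}\label{s:def}
We write $\lambda$ for Lebesgue measure. Throughout, $T$ is an exchange of finitely
many half-open subintervals of $I=[0,1)$, ergodic with respect to $\lambda$. In
particular $T$ has no periodic points. A \emph{roof} is a right-continuous function
$f$ of bounded variation on $I$ such that $0<c\le f\le M$ for some constants $c,M$.
It is the sum of an absolutely continuous function, a jump function and a continuous
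singular function $f_s$. Put
\[S=S(f)=\int_If'\,d\lambda .\]
If $f$ is \emph{piecewise absolutely continuous}, that is, $f_s=0$ and there are
finitely many jumps, then $S$ is the sum of the jumps $f(\beta^-)-f(\beta^+)$ of
$f$ viewed on the circle $\T=\R/\Z$.

Let $f^{(n)}$, $n\in\Z$, be the cocycle determined by $f^{(1)}=f$ and
$f^{(m+n)}=f^{(m)}+f^{(n)}\circ T^m$. The special flow $T^f=(\varphi_t)_{t\in\R}$
acts on $X=\{(x,s):x\in I,\ 0\le s<f(x)\}$ by $\varphi_t(x,s)=[x,s+t]$, where
\[[x,u]=(T^nx,\,u-f^{(n)}(x))\quad\text{if}\quad f^{(n)}(x)\le u<f^{(n+1)}(x).\]
It is a \emph{von Neumann flow} if $f$ is piecewise absolutely continuous and
$S\ne0$. Multiplying $f$ by a positive constant only rescales time. In the proofs we
therefore assume that $\int f\,d\lambda=1$, so that the area $\mu$ is an invariant
probability measure on $X$. The flow is \emph{mildly mixing} if
$\liminf_{t\to+\infty}\mu(B\triangle\varphi_tB)>0$ whenever $0<\mu(B)<1$.

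All flows act on standard probability spaces. A \emph{joining} of several flows is
a measure on the product space which is invariant under the diagonal action and has
the given marginals. We treat the coordinates as random variables. The set of
joinings is compact for convergence on measurable rectangles. Almost all ergodic
components of a joining of ergodic flows are joinings of the same flows. A joining
of $T^f$ with a flow on $(Y,\nu)$ is a \emph{finite extension of $\nu$} if its
conditional measures over $Y$ have finite support. The law $\mu_t$ of
$(z,\varphi_tz)$ is called \emph{off-diagonal}. A flow has \emph{MSJ} if each of its
ergodic two-fold self-joinings is the product measure or is off-diagonal.

We describe a pair of points $z=(x,s)$, $z'=(x',s')$ of $X$ by
\[\Theta(z,z')=(x,x',s'-s)\in Q:=[0,1]^2\times[-M,M].\]
If $E\subset X\times X$ is a Borel set invariant under all
$\varphi_t\times\varphi_t$, put
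\[\widetilde E=\{(x,x',r)\in I\times I\times\R:([x,0],[x',r])\in E\}.\]
Then $E=\Theta^{-1}\widetilde E$, and $\widetilde E$ is invariant under the
$\Z^2$-action
\[\Phi_{a,b}(x,x',r)=(T^ax,\,T^bx',\,r+f^{(a)}(x)-f^{(b)}(x')).\]
The lines $\{(x,x')\}\times\R$ are called \emph{vertical}. For a Borel set
$K\subset\R^3$ define
\begin{align*}
\thk(K)&=\sup_{x,x'}\lambda\{r:(x,x',r)\in K\},\\
Z_t(K)&=\{x\in I:(x,\,T^jx,\,t-f^{(j)}(x))\in K\text{ for some }j\in\Z\},
\end{align*}
and let $K^\delta$ be the open $\delta$-neighbourhood of $K$ in the maximum norm.
For compact $K$ we have
\begin{equation}\label{eq:usc}
\thk(K^\delta)\to\thk(K)\quad\text{as }\delta\to0 .
\end{equation}
Indeed, if $\delta_n\to0$ and $(x_n,x_n')\to(x,x')$, then the section of
$K^{\delta_n}$ over $(x_n,x_n')$ eventually lies in any given neighbourhood of the
section of $K$ over $(x,x')$.

\section{Absence of rigid factors}
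We begin with an inequality in one real variable.

\begin{Lemma}\label{lm:one}
Let $F$ be right-continuous and of bounded variation on a bounded open interval $J$,
and let $v$ be the total variation of the singular part of the measure $dF$. For
every open $W\subset\R$ and every $\sigma\in\R$,
\[|\sigma|\,\lambda\{x\in J:F(x)\in W\}\le\lambda(W)+v+2\int_J|F'-\sigma|\,d\lambda .\]
\end{Lemma}

\begin{proof}
We may assume that $\sigma>0$ and $\lambda(W)<\infty$. Let $F_-$ be the negative
variation function of $F$, and let $\psi(y)=\lambda(W\cap(-\infty,y))$. Since $\psi$
is non-decreasing and $1$-Lipschitz, $\psi\circ F+F_-$ is non-decreasing. Its total
increment is at most $\lambda(W)+v+\int_J(F')^-$. At almost every $x$ with
$F(x)\in W$ its derivative is $F'+(F')^-=(F')^+$. Hence
\[\int_{\{F\in W\}}(F')^+\,d\lambda\le\lambda(W)+v+\int_J(F')^-\,d\lambda .\]
It remains to use $\sigma\le(F')^++|F'-\sigma|$ and $(F')^-\le|F'-\sigma|$.
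\end{proof}

\begin{Prop}\label{pr:main}
Let $\Sigma\subset I$ be a finite set containing the left endpoints of the exchanged
intervals. Let $v$ be the total variation of the singular part of $df$ on
$I\setminus\Sigma$. There is $C=C(T,f,\Sigma)>0$ such that every compact
$K\subset[0,1]^2\times[-M-1,M+1]$ satisfies
\[|S|\,\lim_{\delta\to0}\,\limsup_{t\to+\infty}\lambda(Z_t(K^\delta))\le v+C\thk(K).\]
\end{Prop}

\begin{proof}
Put $R=M+2$ and fix $\delta,\vep\in(0,1)$. For large $t$ let
$m=\lfloor(1-\vep)t\rfloor$ and $n=\lceil(1+\vep)t\rceil$. By the ergodic theorem,
the measure of
\[G_t=\{x:f^{(m)}(x)<t-R,\ f^{(n)}(x)>t+R\}\]
tends to $1$. Remove from $I$ the sets $T^{-i}\Sigma$, $0\le i<n$, and the multiples
of $1/n$. What remains is a union of at most $(\#\Sigma+1)n$ open intervals $J$,
each of length at most $1/n$, on which $T,\dots,T^n$ are translations. Put
\[V_J=\sum_{0\le i<n}\var(f,T^iJ),\qquad V'_J=\sum_{m\le i<n}\var(f,T^iJ).\]
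For fixed $i<n$ the intervals $T^iJ$ are pairwise disjoint and avoid $\Sigma$.
Therefore $\sum_JV_J\le n\var f$ and $\sum_JV_J'\le(n-m)\var f$. For the same reason
the singular parts of $df^{(n)}$ on the intervals $J$ have total variation at most
$nv$ altogether.

Call $J$ \emph{good} if $V'_J\le\delta$. For large $t$ the remaining intervals have
total length at most
\[\frac{(n-m)\var f}{\delta n}\le\frac{3\vep\var f}{\delta}.\]
In each good $J$ choose a point $x_J$ and set
\[A_J=\{j\in\Z\cap[m,n]:|t-f^{(j)}(x_J)|\le R+V_J\}.\]
Since $f\ge c$, we have $\#A_J\le1+2(R+V_J)/c$. Thus $\sum_J\#A_J\le Cn$, where
\[C=(\#\Sigma+1)(1+2R/c)+2\var f/c .\]

Let $J$ be good, let $x\in J\cap G_t\cap Z_t(K^\delta)$, and take $j$ with
$(x,T^jx,t-f^{(j)}(x))\in K^\delta$. Then $|t-f^{(j)}(x)|\le R$, so $m\le j\le n$,
and consequently $j\in A_J$. The function $f^{(n)}-f^{(j)}$ oscillates by at most
$\delta$ on $J$. Hence, once $1/n\le\delta$,
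\[\bigl(x_J,\ T^jx_J,\ t-f^{(n)}(x)+f^{(n)}(x_J)-f^{(j)}(x_J)\bigr)\in K^{2\delta}.\]
So $f^{(n)}(x)$ lies in an open set $W_J$, independent of $x$, of measure at most
$\#A_J\cdot\thk(K^{2\delta})$. Apply Lemma~\ref{lm:one} with $F=f^{(n)}$, $W=W_J$
and $\sigma=nS$, sum over the good intervals and divide by $n$. This gives
\begin{multline*}
|S|\,\lambda(Z_t(K^\delta))\le C\thk(K^{2\delta})+v
+2\Bigl\|\frac{(f')^{(n)}}{n}-S\Bigr\|_{L^1}\\
+|S|\Bigl(\lambda(I\setminus G_t)+\frac{3\vep\var f}{\delta}\Bigr).
\end{multline*}
Let $t\to+\infty$ and use the ergodic theorem for $f'$. Then let $\vep\to0$, and
finally let $\delta\to0$, using \eqref{eq:usc}.
\end{proof}

\begin{Th}\label{th:mm}
Let $T$ be an ergodic interval exchange transformation and let $f$ be a positive
function of bounded variation, bounded away from zero, with
\[\var f_s<\Bigl|\int_If'\,d\lambda\Bigr|.\]
Then $T^f$ is mildly mixing. In particular, every von Neumann flow is mildly mixing.
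\end{Th}

\begin{proof}
Put enough jump points of $f$ into $\Sigma$ to have $v<|S|$. Suppose that $B$ is a
Borel set with $0<\mu(B)<1$ and $\mu(B\triangle\varphi_{t_n}B)\to0$, where
$t_n\to+\infty$. We may assume that $\mu_{t_n}$ converges to a joining $\rho$. Then
$1_B(z)=1_B(z')$ for $\rho$-a.e.\ $(z,z')$.

Let $E$ be the set of pairs for which the functions $t\mapsto1_B(\varphi_tz)$ and
$t\mapsto1_B(\varphi_tz')$ agree a.e.\ and are not a.e.\ constant. This set is Borel
and invariant, and $\rho(E)=1$ by Fubini's theorem and ergodicity. The periods of a
non-constant element of $L^\infty(\R)$ form a discrete group. So $\widetilde E$ meets
each vertical line in a countable set.

Given $\vep>0$, choose a compact $K\subset\widetilde E\cap Q$ with
$\rho(\Theta^{-1}K)>1-\vep$. Then $\thk(K)=0$. For $\delta>0$ the set
\[U=\{((x,s),z')\in\Theta^{-1}(K^\delta):s<c\}\]
is relatively open in $X\times X\subset\R^4$, so it is a countable disjoint union of
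measurable rectangles. Hence $\liminf_n\mu_{t_n}(U)\ge\rho(U)\ge c-\vep$. On the
other hand,
\[\Theta((x,s),\varphi_t(x,s))=(x,T^jx,t-f^{(j)}(x))\]
for some $j$, so $\mu_t(U)\le c\,\lambda(Z_t(K^\delta))$. Proposition~\ref{pr:main}
now yields $|S|(1-\vep/c)\le v$, which is false for small $\vep$.
\end{proof}

The inequality in Theorem~\ref{th:mm} has to be strict. Related coboundaries of
bounded variation were constructed by Voln\'y \cite{Vo}.

\begin{Prop}\label{pr:sharp}
For every irrational rotation $Tx=x+\alpha$ there is a continuous roof $f$ with
$\var f_s=\int f'\,d\lambda=1$ such that $T^f$ has discrete spectrum.
\end{Prop}

\begin{proof}
We choose integers $N_n\ge4N_{n-1}$ inductively. Put
$P_n=\prod_{j\le n}(1+\cos2\pi N_jx)$, and let $g_n$ be the zero-mean primitive of
$P_n-P_{n-1}=P_{n-1}\cos2\pi N_nx$. The frequencies of $g_n$ have the form
$l=\pm N_n+k$ with $|k|\le N_1+\dots+N_{n-1}$, and its Fourier coefficients are
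$O(1/N_n)$. Dividing them by $e^{2\pi il\alpha}-1$, we obtain a trigonometric
polynomial $h_n$ with $g_n=h_n\circ T-h_n$.

Keep the earlier choices fixed and let $N_n\to\infty$ in such a way that
$N_n\alpha\to1/2$ mod~$1$. The divisors tend to $-e^{2\pi ik\alpha}-1\ne0$. We can
therefore arrange that $\|g_n\|_\infty+\|h_n\|_\infty<2^{-n}$. Then $f=2-\sum_ng_n$
is continuous, positive and cohomologous to the constant $2$, so $T^f$ has discrete
spectrum. Moreover $df=\lambda-\nu$, where the Riesz product $\nu=\lim P_n\lambda$
is a continuous singular probability measure \cite[Ch.~V, \S7]{Zy}.
\end{proof}

\section{Linked points in towers}
From now on $T^f$ is a von Neumann flow, and $\Sigma$ consists of the left endpoints
of the exchanged intervals and the discontinuities of $f$. Thus
Proposition~\ref{pr:main} holds with $v=0$.

\begin{remark}\label{rk:prod}
By Theorem~\ref{th:mm}, each $\varphi_s$ with $s\neq0$ is ergodic, and hence disjoint
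from the identity. So a joining of $T^f$ with any flow which is invariant under
$\varphi_s\times\mathrm{Id}$ for some $s\ne0$ is the product measure.
\end{remark}

Call a subset of $\R^3$ a \emph{graph} if it meets each vertical line at most once.

\begin{definition}
Points $z,z'\in X$ are \emph{linked} if there is a compact graph $K\subset Q$ for
which both limits
\[\lim_{u\to\pm\infty}\frac1u\int_0^u1_K(\Theta(\varphi_tz,\varphi_tz'))\,dt\]
exist and are greater than $1/2$. This relation is symmetric.
\end{definition}

\begin{Lemma}\label{lm:graph}
Let $\kappa\ne\mu\otimes\mu$ be an ergodic self-joining of $T^f$. There is an
invariant Borel set $E$ with $\kappa(E)=1$ such that $\widetilde E$ is a graph.
Moreover, $\kappa$-almost every pair is linked.
\end{Lemma}

\begin{proof}
A Borel flow admits an equivariant Borel embedding into a continuous flow on a compact
metric space \cite{Va}. Let $E$ be the set of pairs which are generic for $\kappa$ in
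such a model. If $(z,z')$ and $(z,\varphi_sz')$ both belong to $E$, then $\kappa$ is
invariant under $\mathrm{Id}\times\varphi_s$, and $s=0$ by Remark~\ref{rk:prod}. So
$\widetilde E$ is a graph. For the last claim, apply the ergodic theorem to a compact
$K\subset\widetilde E\cap Q$ with $\kappa(\Theta^{-1}K)>1/2$.
\end{proof}

\begin{Lemma}\label{lm:l1}
Let $g\in L^1(I)$ have zero mean and let $B\ge1$. Then $\int_Jg^{(i)}d\lambda\to0$ as
$\lambda(J)\to0$, uniformly over Borel sets $J$ and integers $i\ge0$ such that no
point belongs to more than $B$ of the sets $T^jJ$, $0\le j<i$.
\end{Lemma}

\begin{proof}
By ergodicity, for every $\vep>0$ we can write $g=u-u\circ T+r$ with $u$ bounded and
$\|r\|_{L^1}<\vep$. Then $|\int_Jg^{(i)}d\lambda|\le2\|u\|_\infty\lambda(J)+B\vep$.
\end{proof}

A \emph{tower} is a pair $(J,h)$, where $J$ is an open interval such that the sets
$T^iJ$, $0\le i<h$, are pairwise disjoint and avoid $\Sigma$. Its \emph{width} is
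$w=\lambda(J)$ and its \emph{area} is $hw$. A point $x=T^iy$ with $y\in J$ and
$0\le i<h$ has \emph{position}
\[\Bigl(\frac{y-\inf J}{w},\ \frac ih\Bigr)\in[0,1]^2\]
in the tower. The two coordinates are its \emph{horizontal} and \emph{vertical}
positions.

Consider a sequence of towers whose widths tend to zero and whose areas are bounded
away from zero. We suppress the index of the sequence. Uniformly in $y,y'\in J$ and
$0\le i\le h$,
\begin{align}
f^{(i)}(y')-f^{(i)}(y)&=Si(y'-y)+o(1),\label{eq:shear}\\
f^{(i)}(y)&=i+o(h).\label{eq:time}
\end{align}
The first formula is Lemma~\ref{lm:l1} for $f'-S$. The second follows from
Lemma~\ref{lm:l1} for $f-1$, because $f^{(i)}$ oscillates by at most $\var f$ on $J$
and $1/w=O(h)$.

\begin{Lemma}\label{lm:gap}
There is $\eta=\eta(T,f)>0$ with the following property. Let $z=(x,s)$ and
$z'=(x',s')$ be linked. Suppose that $x$ and $x'$ belong to each of a sequence of
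towers with widths tending to zero and areas bounded away from zero, and that their
positions in each tower differ by at most $\eta$ in both coordinates. Then $z$ and
$z'$ lie on the same orbit.
\end{Lemma}

\begin{proof}
Choose $0<\eta\le1/4$ with $2\eta|S|\le1$ and $16CM\eta<1$, where $C$ comes from
Proposition~\ref{pr:main}. We may assume that $hw\to A>0$. Write $x=T^ay$ and
$x'=T^{a'}y'$ with $y,y'\in J$ and $0\le a,a'<h$. Then $z=[y,\tau]$ and
$z'=[y',\tau+t]$, where
\[\tau=f^{(a)}(y)+s,\qquad\tau+t=f^{(a')}(y')+s'.\]
By \eqref{eq:time}, $0\le\tau\le h+o(h)$ and $|t|\le\eta h+o(h)$.

Suppose first that $t$ is bounded along a subsequence. Since
\[c|a'-a|\le|f^{(a')}(y)-f^{(a)}(y)|\le|t|+M+\var f,\]
the difference $a'-a$ equals some fixed $l$ infinitely often. For these towers
$|T^lx-x'|=|y-y'|\le w$. Hence $x'=T^lx$, as required.

Otherwise, passing to a subsequence and exchanging $z$ with $z'$ if necessary, we have
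$t\to+\infty$. We show that this is impossible. Let $K$ be a compact graph linking $z$
and $z'$. The window $[-\tau,-\tau+h/2]$ lies in $[-2h,2h]$. So eventually the set of
$u\in[0,h/2]$ with $\Theta([y,u],[y',u+t])\in K$ has measure at least $h/4$. For such
$u$,
\begin{equation}\label{eq:inK}
\bigl(T^iy,\ T^jy',\ t+f^{(i)}(y)-f^{(j)}(y')\bigr)\in K,
\end{equation}
where $f^{(i)}(y)\le u<f^{(i+1)}(y)$ and $f^{(j)}(y')\le u+t<f^{(j+1)}(y')$. By
\eqref{eq:time}, we have $0\le i,j<h$ and $|j-i|\le\eta h+o(h)$. Since $f\le M$, at
least $h/(4M)$ different values of $i$ occur.

For such $i,j$ and any $\xi\in J$, compare \eqref{eq:inK} with the point
\begin{equation}\label{eq:pt}
\bigl(T^i\xi,\ T^j\xi,\ t+f^{(i)}(\xi)-f^{(j)}(\xi)\bigr).
\end{equation}
The first two coordinates differ by at most $w$. By \eqref{eq:shear}, the third
coordinates differ by
\[Si(\xi-y)-Sj(\xi-y')+o(1)=S(i-j)(\xi-y)+Sj(y'-y)+o(1).\]
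In absolute value this is at most $r+o(1)$, where $r=2\eta|S|A\le1$. Put
$K_r=K+\{(0,0)\}\times[-r,r]$, so that $\thk(K_r)\le2r$. For each $\delta>0$, all the
points \eqref{eq:pt} eventually lie in $K_r^\delta$. The third coordinate of
\eqref{eq:pt} equals $t-f^{(j-i)}(T^i\xi)$, so $T^iJ\subset Z_t(K_r^\delta)$ for every
$i$ that occurs. Thus $\lambda(Z_t(K_r^\delta))\ge hw/(4M)$, and
Proposition~\ref{pr:main} gives
\[\frac{|S|A}{4M}\le2Cr=4C\eta|S|A .\]
This contradicts the choice of $\eta$.
\end{proof}

\section{Joinings}
The flow has no periodic orbits. Therefore, if two coordinates $z,z'$ of an ergodic
joining lie on the same orbit with positive probability, then $z'=\varphi_sz$ almost
surely for some constant $s$. The next proposition says that $T^f$ has finite joining
rank in the sense of \cite{Ki}.

\begin{Prop}\label{pr:rank}
There is $N$ such that every ergodic $N$-fold self-joining of $T^f$ has two coordinates
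which are independent or lie on the same orbit.
\end{Prop}

\begin{proof}
Let $0<\ell<1$. For each point of $\Sigma\cup\{\ell\}$, cut $(0,\ell)$ at the first
visit of its backward orbit to $(0,\ell)$, time zero included. The pieces, with their
first return times, form at most $\#\Sigma+2$ towers, which cover $I$ up to a null set.
Let $\ell\to0$ along a sequence such that the number of towers is constant, their areas
converge, and the areas with limit zero are summable. Discard the towers of the latter
kind. By the Borel--Cantelli lemma, almost every $x$ belongs to one of the remaining
towers at all but finitely many stages.

Divide the square of positions of each tower into $\lceil1/\eta\rceil^2$ equal squares,
and put $N=(\#\Sigma+2)\lceil1/\eta\rceil^2+1$. Suppose that no two coordinates of an
ergodic $N$-fold self-joining are independent. By Lemma~\ref{lm:graph}, almost every
$N$-tuple is pairwise linked. By the pigeonhole principle, two of its members lie over
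the same square of the same tower at infinitely many stages. By Lemma~\ref{lm:gap},
they lie on the same orbit.
\end{proof}

\begin{Th}\label{th:fej}
Let $T^f$ be a von Neumann flow over an ergodic interval exchange transformation. Every
ergodic joining $\rho$ of $T^f$ with an ergodic flow on $(Y,\nu)$ is either
$\mu\otimes\nu$ or a finite extension of $\nu$.
\end{Th}

\begin{proof}
Let $\rho=\int\rho_y\otimes\delta_y\,d\nu(y)$ be different from $\mu\otimes\nu$. The
function $(z,y)\mapsto\rho_y(\{z\})$ is invariant, hence $\rho$-a.e.\ constant. If the
constant is positive, we are done. Suppose then that almost all $\rho_y$ are
non-atomic.

For $L\ge N$, take a typical ergodic component $(z_1,\dots,z_L,y)$ of
$\int\rho_y^{\otimes L}\otimes\delta_y\,d\nu(y)$. Each pair $(z_i,y)$ has law $\rho$,
and the $z_i$ are almost surely distinct. If $z_j=\varphi_sz_i$, then $\rho$ is
invariant under $\varphi_s\times\mathrm{Id}$, so $s=0$ and $i=j$. By
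Proposition~\ref{pr:rank}, any $N$ of the $z_i$ therefore include an independent pair.

Given $m$, Ramsey's theorem now provides $m$ pairwise independent coordinates, say
$z_1,\dots,z_m$, as soon as $L$ is large enough. For $a\in L^2(\mu)$ with zero mean and
$b\in L^2(\nu)$ we obtain
\[m\Bigl|\int a\otimes b\,d\rho\Bigr|\le\Bigl\|\sum_{i\le m}a(z_i)\Bigr\|_2\|b\|_2
=\sqrt m\,\|a\|_2\|b\|_2 .\]
As $m$ is arbitrary, $\rho=\mu\otimes\nu$, a contradiction.
\end{proof}

\begin{Th}\label{th:factor}
Every von Neumann flow over an ergodic interval exchange transformation is a finite
extension of a flow with MSJ.
\end{Th}

\begin{proof}
By Theorem~\ref{th:fej}, two coordinates of an ergodic self-joining are dependent if and
only if each determines the other up to finitely many choices. So dependence of
coordinates is transitive.

Call an ergodic $n$-fold self-joining \emph{reduced} if its coordinates are pairwise
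dependent and lie on pairwise different orbits. The measure $\mu$ is reduced, with
$n=1$, and always $n<N$. Let $\omega$, with coordinates $z_1,\dots,z_n$, be reduced with
the largest possible $n$. Maximality and transitivity give the following.
\begin{itemize}
\item[$(*)$] If an ergodic self-joining $(z_1,\dots,z_n,z')$ extends $\omega$ and $z'$
depends on some $z_i$, then $z'=\varphi_sz_l$ for some $l$ and some constant $s$.
\end{itemize}

For $b\in\R^n$ let $\omega_b$ be the law of $(\varphi_{b_1}z_1,\dots,\varphi_{b_n}z_n)$.
It is again reduced. By Remark~\ref{rk:prod}, $\omega_b=\omega_{b'}$ exactly when
$b-b'\in\R(1,\dots,1)$. Hence $\Omega=\{\omega_b:b\in\R^n\}$ is an affine space. The
permutations of coordinates which send $\omega$ into $\Omega$ form a finite group $G$
acting affinely on $\Omega$. The barycentre of an orbit is a fixed point. Replacing
$\omega$ by it, we may assume that $G$ fixes $\omega$.

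Fix $i$ and $j$, and join two copies $(z_k)$ and $(z_k')$ of $\omega$ relatively
independently over $z_i=z_j'$. In a typical ergodic component, $(*)$ gives
$z'_k=\varphi_{b_k}z_{\sigma(k)}$ for all $k$. Since $\omega$ is reduced, $\sigma$ is a
permutation. It belongs to $G$, so it fixes $\omega$, and therefore all the $b_k$ are
equal. They vanish because $z_j'=z_i$. Thus
\[\{z_1,\dots,z_n\}=\{z_1',\dots,z_n'\}\quad\text{almost surely.}\]
These two random sets are conditionally independent given $z_i=z'_j$, so they are one
and the same function of that point. As $i$ and $j$ were arbitrary, there is a single
measurable map $\pi$ such that $\pi(z_i)=\{z_1,\dots,z_n\}$ for all $i$,
$\omega$-almost surely.

The map $\pi$ is equivariant, so it defines a factor of $T^f$. Its fibres are finite
because $z\in\pi(z)$. Let $\kappa\neq\mu\otimes\mu$ be an ergodic self-joining of $T^f$.
Join it with $\omega$ over the first coordinate and apply $(*)$ to an ergodic component.
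We find that $\kappa$ is the law of some pair $(z_1,\varphi_sz_l)$, so its image under
$\pi\times\pi$ is off-diagonal. Every ergodic self-joining of the factor is the image of
an ergodic self-joining of $T^f$. Hence the factor has MSJ.
\end{proof}

\section{Minimal self-joinings over typical interval exchanges}
To prove MSJ we have to show that points coupled by a non-product joining do come close
in some towers. We shall read their positions from ergodic sums at rigidity times of
$T$. Such sums at two distant points are also compared in \cite{FL09,Zh}.

\begin{Lemma}\label{lm:ret}
Let $\kappa\ne\mu\otimes\mu$ be an ergodic self-joining of $T^f$, with coordinates
$z=(x,s)$ and $z'=(x',s')$. Let $m_n\in\Z$ and $t_n\in\R$ be such that
$T^{m_n}\to\mathrm{Id}$ in measure and the functions $F_n=f^{(m_n)}-t_n$ are bounded in
probability. Then $F_n(x')-F_n(x)\to0$ in $\kappa$-measure.
\end{Lemma}

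\begin{proof}
Take $E$ from Lemma~\ref{lm:graph}. We have $\varphi_{t_n}z=[T^{m_n}x,s-F_n(x)]$, and
likewise for $z'$. Hence
\[P_n:=\bigl(T^{m_n}x,\ T^{m_n}x',\ s'-s+F_n(x)-F_n(x')\bigr)\]
equals $\Phi_{a,b}\Theta(\varphi_{t_n}z,\varphi_{t_n}z')$ for some random integers $a,b$,
which are bounded in probability as $n$ varies. The law of
$\Theta(\varphi_{t_n}z,\varphi_{t_n}z')$ is $\Theta_*\kappa$, and each measure
$(\Phi_{a,b}\Theta)_*\kappa$ is carried by $\widetilde E$.

Let $\vep>0$. By inner regularity of finitely many of these measures, there is a compact
$K\subset\widetilde E$ which, for every $n$, contains both $P_n$ and $(x,x',s'-s)$ with
probability at least $1-\vep$. A compact graph is the graph of a uniformly continuous
function. The first two coordinates of $P_n$ tend to $(x,x')$ in measure, so the third
one tends to $s'-s$ in measure.
\end{proof}

\begin{Th}\label{th:typ}
Fix an irreducible permutation of $d\ge2$ symbols. For Lebesgue almost every length
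vector, the corresponding interval exchange $T$ has the following property: $T^f$ has MSJ
for every roof $f$ which is absolutely continuous on each exchanged interval and
satisfies $S(f)\ne0$.
\end{Th}

\begin{proof}
Let $\kappa\ne\mu\otimes\mu$ be an ergodic self-joining. Call a sequence of towers
\emph{rigid} if $w\to0$, $hw\to1$, and $T^h$ translates $J$ by a number $\delta=o(w)$. We
claim that the horizontal positions of $x$ and $x'$ in a rigid sequence differ by $o(1)$
in $\kappa$-measure.

Let $y_0$ be the midpoint of $J$. Outside a set of measure $o(1)$ we have $x=T^iy$ with
$0\le i<h$ and $y,y+\delta\in J$. Then $T^hx=x+\delta$ and, by \eqref{eq:shear},
\[f^{(h)}(x)=f^{(h)}(y)+f^{(i)}(y+\delta)-f^{(i)}(y)=f^{(h)}(y_0)+S\,\frac{y-y_0}{w}+o(1).\]
The claim follows from Lemma~\ref{lm:ret}.

We now construct two rigid sequences by Rauzy--Veech induction, following the method of
\cite{Ve84}. Each Rauzy class contains a \emph{standard} permutation, one that sends the
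first interval to the last place and the last interval to the first place \cite{Ra}.
Almost every interval exchange is ergodic, some path of the Rauzy diagram with a positive
matrix ends at that permutation, and the normalized induction is conservative and ergodic
for the Lebesgue measure class \cite{Ve82}. So, for any non-empty open set of normalized
lengths, the induction of almost every $T$ infinitely often follows this path and then
lands in that set.

Consequently, for almost every $T$ there is a constant $B$ such that for each $m\ge5$ we
can find $\ell<1/m$ as follows. The map induced on $[0,\ell)$ exchanges $d$ intervals by
a standard permutation. Their interiors are the bases of towers of heights
$h_1,\dots,h_d$ which fill $I$, with $h_i/h_j\le B$. Their lengths
$\ell_1,\dots,\ell_d$ satisfy
\[|\ell_1-m\ell_d|<\ell_d/m,\qquad\ell-\ell_1-\ell_d<\ell_d/m^2 .\]
Put $a=\ell-\ell_d$ and $b=\ell-\ell_1$. The induced map is $y\mapsto y+b$ on
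$[0,\ell_1)$ and $y\mapsto y-a$ on $[a,\ell)$, and $|mb-a|<2\ell_d/m$.

Let $m\to\infty$. Since $b=o(\ell_1)$ and the heights are comparable, the towers
$\mathcal T_1=((0,\ell_1),h_1)$ form a rigid sequence. Next let
$J=(2\ell_d/m,\ \ell_d-2\ell_d/m)$. The intervals $J+jb$, $0\le j\le m$, are pairwise
disjoint. The last one lies in $(a,\ell)$ and the others lie in $(0,\ell_1)$. Hence
$\mathcal T_2=(J,mh_1+h_d)$ is a tower. Its area tends to $1$, and $T^{mh_1+h_d}$
translates $J$ by $mb-a=o(\ell_d)$. So this sequence is rigid too.

A point of $\mathcal T_1$ lying above $J+jb$, where $j<m$, has horizontal position
$j/m+o(1)$ in $\mathcal T_1$ and vertical position $j/m+o(1)$ in $\mathcal T_2$. Such
points fill $I$ up to measure $o(1)$. Applying the claim to both sequences, we see that
both coordinates of the positions of $x$ and $x'$ in $\mathcal T_2$ differ by $o(1)$ in
measure, and so almost surely along a subsequence. By Lemmas~\ref{lm:graph}
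and~\ref{lm:gap}, $\kappa$ is off-diagonal.
\end{proof}

\section{Minimal self-joinings over all rotations}
Let $Tx=x+\alpha$ be an irrational rotation, with convergents $p_n/q_n$. Recall that
$1/(2q_{n+1})<|q_n\alpha-p_n|<1/q_{n+1}$ and that any $q_n$ consecutive points of an orbit
are $1/(2q_n)$-separated. Let $\beta_1,\dots,\beta_k\in\T$ be the discontinuities of $f$
and let $d_l=f(\beta_l^-)-f(\beta_l^+)$, so that $S=d_1+\dots+d_k$.

\begin{definition}
The collection $(d_1,\dots,d_k)$ \emph{splits} if, for some $m\ge2$, its terms can be
partitioned into $m$ groups with equal sums.
\end{definition}

\begin{Th}\label{th:rot}
Let $T$ be any irrational rotation and let $d_1,\dots,d_k$ be non-zero real numbers with
non-zero sum. The following are equivalent:
\begin{itemize}
\item[(i)] $T^f$ has MSJ for every piecewise absolutely continuous roof $f$ whose jumps
are $d_1,\dots,d_k$;
\item[(ii)] $(d_1,\dots,d_k)$ does not split.
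\end{itemize}
\end{Th}

\begin{remark}\label{rk:split}
Under (ii), no measure $\sum_ld_l\delta_{b_l}$ on an Abelian group is invariant under a
non-zero translation. Indeed, this measure is non-zero and finitely supported, so such a
translation would generate a subgroup of finite order $m\ge2$. The $m$ translates of a
set of coset representatives would then have equal masses, giving a splitting.
\end{remark}

The proof needs some notation and two lemmas. Fix an ergodic self-joining
$\kappa\ne\mu\otimes\mu$. Define $\iota_n:\T\to\T^2$ by $\iota_n(x)=(q_nx,q_{n-1}x)$, and
put
\[H_n=(1,\ q_{n-1}/q_n),\qquad V_n=q_n(q_n\alpha-p_n,\ q_{n-1}\alpha-p_{n-1}).\]
These vectors are bounded, $\det(H_n,V_n)=\pm1$, and $\iota_n(x)=q_nxH_n$ mod $\Z^2$.
Using $p_nq_{n-1}-p_{n-1}q_n=\pm1$, one checks that for $\gamma\in\T$ and $u,y\in\R$,
\begin{equation}\label{eq:lat}
\iota_n(\gamma)=uH_n+yV_n\ \text{in }\T^2
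\iff j:=yq_n\in\Z\ \text{ and }\ \gamma=\frac u{q_n}+j\alpha\ \text{in }\T .
\end{equation}

Call a sequence of indices $n\to\infty$ \emph{convergent} if along it $H_n\to H$,
$V_n\to V$, $\iota_n(\beta_l)\to b_l$ for each $l$, and the law of
$(\iota_n(x),\iota_n(x'))$ under $\kappa$ tends weakly to a measure $\kappa_\infty$. Every
sequence has a convergent subsequence. For a convergent sequence put
$\Lambda=\{(u,y):uH+yV\in\Z^2\}$. For $\xi\in\T^2$ define a $\Lambda$-periodic signed
measure on $\R^2$ by
\[D_\xi=\sum_{l=1}^kd_l\sum_{(u,y):\ \xi+uH+yV=b_l}\delta_{(u,y)} .\]

\begin{Lemma}\label{lm:strip}
For $\kappa_\infty$-almost every $(\xi,\xi')$ we have $D_\xi(\Pi)=D_{\xi'}(\Pi)$ for all
rectangles $\Pi=(0,a]\times[0,y)$, where $y>0$ and $a>0$ is the first coordinate of a
vector of $\Lambda$.
\end{Lemma}

\begin{proof}
There are countably many $a$, and it suffices to consider rational $y$. So we fix $a$ and
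$y$. Let $aH+a'V=(n_1,n_2)\in\Z^2$, and define $a_n,a_n'$ by $a_nH_n+a_n'V_n=(n_1,n_2)$.
Then $a_n\to a$. The integer
\[m_n=-q_na_n'=\pm(n_1q_{n-1}-n_2q_n)\]
satisfies $m_n\alpha=\delta_n:=a_n/q_n$ in $\T$, by \eqref{eq:lat}. By the Denjoy--Koksma
inequality the functions $f^{(q_n)}-q_n$ are uniformly bounded, and hence so are
$F_n=f^{(m_n)}-m_n$. Lemma~\ref{lm:ret} gives $F_n(x')-F_n(x)\to0$ in measure.

Let $T^ix$ and $T^{i'}x'$ be the base points of $\varphi_{yq_n}z$ and $\varphi_{yq_n}z'$.
Then $i/q_n\to y$ and $i'/q_n\to y$ almost surely. As $\kappa$ is invariant, we also have
$F_n(T^{i'}x')-F_n(T^ix)\to0$ in measure. By the cocycle identity,
\begin{multline*}
F_n(T^ix)-F_n(x)=f^{(i)}(x+\delta_n)-f^{(i)}(x)\\
=\int_x^{x+\delta_n}(f')^{(i)}d\lambda
-\sum_ld_l\,\#\{0\le j<i:\beta_l\in(T^jx,T^jx+\delta_n]\}.
\end{multline*}
The arcs appearing here cover each point a bounded number of times. So the integral tends
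to $Say$, by Lemma~\ref{lm:l1}. By \eqref{eq:lat}, the last sum is
$D^n_{\iota_n(x)}((0,a_n]\times[0,i/q_n))$, where $D^n$ is defined like $D$ but from
$H_n$, $V_n$ and $\iota_n(\beta_l)$. The same holds for $x'$. Therefore
\[D^n_{\iota_n(x)}\bigl((0,a_n]\times[0,i/q_n)\bigr)
-D^n_{\iota_n(x')}\bigl((0,a_n]\times[0,i'/q_n)\bigr)\to0\quad\text{in measure.}\]

Since $q_n$ and $q_{n-1}$ are coprime, each non-trivial Fourier coefficient of
$(\iota_n)_*\lambda$ eventually vanishes. The marginals of $\kappa_\infty$ are thus at
most $M$ times Haar measure. So, almost surely, none of the points defining $D_\xi$ or
$D_{\xi'}$ lies on $\partial\Pi$. In that case the two counts are locally constant in all
the parameters, and we may pass to the limit.
\end{proof}

\begin{Lemma}\label{lm:diag}
If the jumps do not split, then $\iota_n(x'-x)\to0$ in $\kappa$-measure along some
subsequence.
\end{Lemma}

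\begin{proof}
We look for a convergent sequence such that $\xi=\xi'$ for $\kappa_\infty$-almost every
pair.

Suppose that $\alpha$ has bounded partial quotients, and take any convergent sequence. By
\eqref{eq:lat}, if $uH_n+yV_n\in\Z^2$ and $y\ne0$, then $|uy|=|j|\,|j\alpha-p|$ for some
integers $j\ne0$ and $p$. This quantity is bounded away from zero. So $\Lambda$ contains
no non-zero vector $(0,y)$, and the first coordinates of its vectors are dense in $\R$. By
Lemma~\ref{lm:strip}, $D_\xi=D_{\xi'}$ on the positive quadrant, and by periodicity on all
of $\R^2$. Thus $\sum_ld_l\delta_{b_l}$ is invariant under translation by $\xi'-\xi$, and
$\xi=\xi'$ by Remark~\ref{rk:split}.

Suppose now that the partial quotients are unbounded. Choose indices $n$ with
$q_{n+1}/q_n\to\infty$ such that both sequences $(n)$ and $(n+1)$ are convergent. Below,
the subscripts $1$ and $2$ denote coordinates in $\T^2$.

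Along $(n+1)$ we have $H=(1,0)$ and $V=(\theta,\pm1)$ for some $\theta$. We may take $a=1$
in Lemma~\ref{lm:strip}. The solutions of $\xi+uH+yV=b_l$ with $0<u\le1$ correspond
bijectively to the numbers $y\equiv\pm(b_l-\xi)_2$ mod~$1$. The lemma therefore says that
the measure $\sum_ld_l\delta_{(b_l)_2}$ on $\T$ is invariant under translation by
$\xi_2'-\xi_2$. Hence $\xi_2'=\xi_2$, which means that $q_n(x'-x)\to0$ in $\T$, in
measure.

Along $(n)$ we have $H=(1,\theta')$ and $V=(0,\pm1)$, and we have just shown that
$\xi_1'=\xi_1$. Since $(1,\mp\theta')\in\Lambda$, we may again take $a=1$. The solutions
with $0<u\le1$ are now given by
\[u=u_l\equiv(b_l-\xi)_1,\qquad y\equiv\pm\bigl((b_l-\xi)_2-\theta'u_l\bigr)\pmod 1,\]
and the numbers $u_l$ are the same for $\xi$ and $\xi'$. So
$\sum_ld_l\delta_{(b_l)_2-\theta'u_l}$ is invariant under translation by $\xi_2'-\xi_2$.
Hence $\xi=\xi'$.
\end{proof}

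\begin{proof}[Proof of Theorem~\ref{th:rot}]
Assume (ii), and let $\kappa$ be as above. By Lemma~\ref{lm:diag} and \eqref{eq:lat},
along a subsequence we have almost surely
\[x'=x+u_n/q_n+j_n\alpha\quad\text{with}\quad u_n\to0,\quad j_n/q_n\to0 .\]
Put $h=q_n$ and $w=1/(2q_n\#\Sigma)$. Let $J$ be the open arc of length $w$ centred at
$T^{-\lfloor h/2\rfloor}x$. The arcs $T^iJ$, $0\le i<h$, are pairwise disjoint. They avoid
$\Sigma$ unless $x$ lies in a set of Lebesgue measure at most $hw\,\#\Sigma=1/2$. So, with
positive probability, $(J,h)$ is a tower for infinitely many $n$. These towers have area
$1/(2\#\Sigma)$, and the positions of both $x$ and $x'$ in them tend to $(1/2,1/2)$. By
Lemmas~\ref{lm:graph} and~\ref{lm:gap}, $\kappa$ is off-diagonal. This proves (i).

Conversely, suppose that the jumps split into groups numbered $0,\dots,m-1$. Put
$\beta_l=r/m+l\alpha$ if $d_l$ belongs to the group $r$. These points are distinct. For a
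large constant $L$, the roof $f(x)=L+\sum_ld_l\{x-\beta_l\}$ has the prescribed jumps and
is cohomologous to the roof
\[g(x)=L+\frac Sm\sum_{r=0}^{m-1}\Bigl\{x-\frac rm\Bigr\}.\]
The map $(x,s)\mapsto(x+1/m,s)$ commutes with $T^g$. It has order $m$, so it is not one of
the maps $T^g_t$. Thus $T^f\cong T^g$ does not have MSJ.
\end{proof}

\begin{problem}
When the jumps split, Theorem~\ref{th:factor} still applies, but we do not know whether the
finite extension is always a group extension. Is every von Neumann flow over a rotation
$2$-simple?
\end{problem}

For each irrational $\alpha$, Section~3 of \cite{FL06} constructs a flow on $\T^2$ which is
smooth away from one simple pole and preserves a smooth measure. The torus is the union of a
family of periodic orbits and one ergodic component of positive measure. On that component
the flow is isomorphic to a special flow over the rotation by $\alpha$, under a piecewise
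smooth roof with exactly one jump. A single jump never splits, so Theorems~\ref{th:mm}
and~\ref{th:rot} give the following.

\begin{Cor}\label{cor:smooth}
For every irrational $\alpha$, the toral flow of \cite[Section~3]{FL06} is mildly mixing and
has MSJ on its ergodic component of positive measure.
\end{Cor}

\end{document}
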